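\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Fitt}{Fitt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\Ad}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\N}{\mathcal N}
\newcommand{\KK}{\mathcal K}
\newcommand{\XX}{\mathcal X}
\newcommand{\R}{\mathcal R}
\newcommand{\FF}{\mathcal F}
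\newcommand{\LL}{\mathbf L}
\newcommand{\Ss}{\mathfrak S}
\newcommand{\p}{\mathfrak p}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}

\title{\bf $\boldsymbol p$-adic L-functions of elliptic curves,\\ exceptional zeros and Selmer ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $E$ be a modular elliptic curve without complex multiplication over a totally real field $F\ne\QQ$, with good ordinary or multiplicative reduction above a prime $p$. By work of Spie{\ss} and Deppe, its $p$-adic L-function vanishes to order at least $n$, the number of split multiplicative primes above $p$. We raise this bound to $n+r_p$, where $r_p$ is the corank of the $p^\infty$-Selmer group. This is the order predicted by Mazur, Tate and Teitelbaum. We prove the bound over every totally imaginary quadratic extension of $F$ unramified above $p$, and over $F$ itself outside one explicit case. There is no condition on $p$, on its ramification in $F$, or on $E[p]$.
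\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $E$ be a modular elliptic curve over a number field $F$. Suppose that $E$ is \emph{$p$-ordinary}, that is, its reduction above the prime $p$ is good ordinary or multiplicative. Write $n(E/F)$ for the number of split multiplicative primes above $p$, and $r_p(E/F)\ge\rank E(F)$ for the corank of the $p^\infty$-Selmer group. Extending work of Spie{\ss} \cite{Sp} on totally real fields, Deppe \cite{De} constructed a $p$-adic L-function $L_p(E/F,\underline s)$, with one variable for each $\ZZ_p$-extension in a chosen independent set, and proved
\[\ord_{\underline s=\underline 0}L_p(E/F,\underline s)\ge n(E/F).\]
The term of degree $n(E/F)$ has since been expressed through automorphic L-invariants \cite{BG,BW2}.

This bound accounts only for the zeros forced by Euler factors. The $p$-adic Birch and Swinnerton-Dyer conjecture of \cite{MTT} leads one to expect
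\begin{equation}\label{main}
\ord_{\underline s=\underline 0}L_p(E/F,\underline s)\ge n(E/F)+r_p(E/F),
\end{equation}
and indeed equality. For $F=\QQ$, \eqref{main} is a theorem of Kato \cite[Thm.~18.4]{Ka}. Euler systems give related bounds for rational curves over imaginary quadratic fields in which $p$ splits \cite{KLZ}, and for curves over real quadratic fields \cite{LZ}. Over a general totally real field, Wan \cite{Wa} proved the opposite divisibility in the main conjecture. In favourable cases it can be turned into an equality by anticyclotomic results such as \cite{Lo}. That route needs $p\ge5$ unramified in $F$ and several conditions on $E[p]$.

We prove \eqref{main} without conditions of this kind.

\begin{thmA}
Let $F\neq\QQ$ be totally real, and let $E/F$ be modular, $p$-ordinary and without complex multiplication. Let $K/F$ be a totally imaginary quadratic extension unramified above $p$. Then, in the $[F:\QQ]+1$ cyclotomic and anticyclotomic variables,
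\[\ord_{\underline s=\underline 0}L_p(E/K,\underline s)\ge n(E/K)+r_p(E/K).\]
\end{thmA}

\begin{thmB}
Let $F$ be totally real, and let $E/F$ be $p$-ordinary, without complex multiplication, and attached to an automorphic representation $\pi$. Assume one of the following:
\begin{enumerate}
\item[(i)] $[F:\QQ]$ is odd;
\item[(ii)] $\pi_v$ is square-integrable at some finite $v\nmid p$ (for example, $j(E)$ is not integral at $v$);
\item[(iii)] the root number of $E/F$ is $(-1)^{n(E/F)}$.
\end{enumerate}
Then the cyclotomic $p$-adic L-function satisfies
\[\ord_{s=0}L_p(E/F,s)\ge n(E/F)+r_p(E/F).\]
\end{thmB}

Under Leopoldt's conjecture these are all the variables. Both theorems follow from an analogue over $K$ of Kato's divisibility in the main conjecture (theorem \ref{div}). We do not prove equality in \eqref{main}. Nor do we treat the case where (i)--(iii) all fail, or curves that do not come from a totally real field.

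The proof uses no Euler system. We add auxiliary primes at which the Euler factor of $E$ vanishes modulo a high power of $p$, and so create new exceptional zeros. The main point is a formula for the leading term at these zeros: it is $L_p(E/K)$ times a regulator defined by Galois cohomology. The leading term has no poles. For suitable auxiliary primes, the denominator of the regulator is essentially the characteristic power series of the Selmer group, which must therefore divide $L_p(E/K)$.

Sections \ref{prel} and \ref{local} contain notation and local lemmas. In section \ref{cohom} we define the leading term and the regulator, and choose the auxiliary primes. In section \ref{theta} we prove the formula at non-central critical points of higher weight, by Ribet's method \cite{Ri} applied to theta lifts to definite unitary groups. In section \ref{result} we pass to weight $2$ and deduce the theorems.

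Several ideas are borrowed. Ribet's method was used for leading terms at trivial zeros in \cite{DDP,DK}, and for non-tempered lifts in \cite{Br}; our version follows \cite{BC}. The leading terms are analogues of Kurihara's numbers \cite{Ku}, the primes are chosen in the spirit of \cite{MR}, and the limits over auxiliary primes are those of \cite{Sw}.

\section{Preliminaries}\label{prel}

Until section \ref{last}, $F$, $K$ and $E$ are as in theorem A. Put $d=[F:\QQ]$, and let $c\in G_F$ be a complex conjugation. We fix an isomorphism $\CC\cong\overline{\QQ}_p$. Frobenius elements are geometric, and $\N$ is the cyclotomic character.

\subsection{The $p$-adic L-function}

Let $\Gamma=\Gamma^+\times\Gamma^-$ be the product of the Galois groups of the cyclotomic $\ZZ_p$-extension and the anticyclotomic $\ZZ_p^d$-extension of $K$. Let $\gamma$ generate $\Gamma^+$, and put $\Lambda=\ZZ_p[[\Gamma]]$. Up to a non-zero constant and an element of $\Gamma$, the measure $L_p(E/K)$ of \cite{De} is characterised by
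\begin{equation}\label{interp}
L_p(E/K)(\chi)=\prod_{\p|p}\gamma(\tfrac12,\nu_\p\chi_\p)^{-1}\cdot L^{(p)}(\tfrac12,\pi_K\otimes\chi)
\end{equation}
for $\chi$ of finite order. Here $\gamma(s,\cdot)$ is Tate's local factor, and $\nu_\p$ is unramified with $\nu_\p(\varpi)=\alpha_\p q_\p^{-1/2}$, where $\alpha_\p$ is the unit root of Frobenius ($\pm1$ at multiplicative primes). The same formula holds over totally real fields.

\subsection{Hida families}

By Hida's theory (\cite{Hi1}; see also \cite[\S2]{BDJ}), $\pi$ lies in an ordinary family over a small disc of parallel weights, with coefficients in $\ZZ_p[[x]]$. Fix a sequence $\KK$ of integers $k>2$, tending $p$-adically to $2$, at which the family gives cuspidal representations $\pi_k$ of $\PGL_2(\Ad_F)$ of weight $k$, unramified above $p$. Put $\pi_2=\pi$. Away from $p$ the inertial types and the ranks of monodromy are constant, so the base changes $\pi_{k,K}$ have the same tame conductor.

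Let $\rho_k:G_F\to\GL_2(\ZZ_p)$ be the associated representation with determinant $\N$, and $V_k$ the underlying $\QQ_p$-space. Thus $V_2=V_pE$. Above $p$ there is a stable line $V_k^+$, an unramified twist of $\N^{k/2}$. As $k\to2$, the $\rho_k$ and these lines converge uniformly.

\begin{defi}
Let $\XX$ be the set of characters $\chi=\xi\N^j$ of $\Gamma$ with $j\ge2$ and $\xi$ a crystalline character of $\Gamma^-$. The Hecke character $\xi$ has infinite components $(z/\bar z)^{m_v}$. We call $\chi$ \emph{$k$-critical} if $|m_v|+j<k/2-1$ for all $v$.
\end{defi}

The set $\XX$ is Zariski dense in $\operatorname{Spec}\Lambda$. Each of its elements is $k$-critical for all large $k\in\KK$, and for given $k$ only finitely many are $k$-critical. We write $\OO$ for the integers of a sufficiently large finite extension of $\QQ_p$.

\subsection{Auxiliary primes}\label{aux}

Fix an additive character of $\Ad_F/F$, positive at infinity and unramified above $p$. Fix a finite set $S$ of primes of $F$, containing those above $p$ and those at which this character, $K$ or $\pi$ ramifies. We require that $S$ contain two primes $v_1,v_2\nmid p$ split in $K$, and that $\OO_{K,S}$ be principal.

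Let $H\subseteq G_{K,S}$ be the subgroup fixing the maximal abelian extension of $K$ unramified outside $S$ and all $p$-power roots of $S$-units. Since $G_{K,S}/H$ is solvable, Serre's open image theorem shows that $\rho_2(H)$ is open in $\SL_2(\ZZ_p)$.

Suppose that a prime $w\notin S$ of $K$ splits completely in the field of $p^M$-th roots of all $S$-units. By class field theory there is a surjection $\psi_w:G_K\to\ZZ/p^M$ which is totally ramified at $w$, unramified elsewhere, and trivial on the decomposition groups at $S$. We take $\psi_{\bar w}$ to be the conjugate of $\psi_w$. Let $\tau_w$ be an inertia element with $\psi_w(\tau_w)=1$.

\begin{defi}
A \emph{datum} of weight $k$ consists of $g_0,\dots,g_h\in H$ such that $\rho_k(g_0)$ has no eigenvalue $1$ and $\rho_k(g_i)$ is unipotent and non-trivial for $i\ge1$. Put $g_{-1}=g_0$.

A \emph{system} for the datum consists, for each $M\ge1$, of primes $w_{-1},w_0,\dots,w_h$ as above, of degree one and with distinct residue characteristics, and of Frobenius elements at them. We require that $\Fr_{w_i}\to g_i$ in $G_{K,S}$ as $M\to\infty$, and that
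\[(\psi_{w_a}-\psi_{\bar w_a})(\Fr_{w_i})=1\qquad(a\le 0,\ i\ge1).\]
\end{defi}

Systems exist by Chebotarev's theorem, because the characters in the last condition are totally ramified outside $S$. Let $Q=Q_M$ be the set of all $w_i$ and $\bar w_i$, and $Q'$ the subset with $i\ge1$. Put
\[\Ss=\OO[[t_{-1},t_0,\dots,t_h]],\qquad \Psi=\prod_i(1+t_i)^{\psi_{w_i}-\psi_{\bar w_i}},\qquad y=t_{-1}+t_0 .\]
The character $\Psi$ takes values in the quotient $\OO[\Delta_M]$ of $\Ss$, where $\Delta_M=(\ZZ/p^M)^{h+2}$. Characters of $\Delta_M$ thus become anticyclotomic Hecke characters, trivial at $S$ and at infinity. Call one \emph{primitive} if it ramifies at all of $Q$. The primitive characters are the points of the reduced ring
\[\Ss_M=\Ss\big/\bigl(((1+t_i)^{p^M}-1)/t_i\bigr)_i .\]
Let $\fa$ be the ideal generated by the $t_i$. We give $t_{-1},t_0$ \emph{degree} $1$ and the other variables degree $2$.

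All limits in $M$ are taken along a non-principal ultrafilter. Let $X_M$ be $\Ss$-modules with a bounded number of generators. Their \emph{limit} $X$ is the inverse limit over $n$ of the ultraproducts of the $X_M/\m^n$, where $\m$ is the maximal ideal. For example, the limit of $\Ss_M$ is $\Ss$. Relations in $X$ are limits of relations in the $X_M$. Hence every element of the Fitting ideal $\Fitt X$ is a limit of elements of $\Fitt X_M$.

If $G_{K,S\cup Q_M}$ acts on $X_M$, the ultraproduct of these groups acts on $X$. The cohomology of $X$ and of its subquotients is defined by the same double limit. For fixed $n$ the cohomology groups have bounded order, so exact sequences and duality pass to the limit (cf.\ \cite{Sw}). The same definitions apply over $\Lambda$, and to any index set with an ultrafilter along which $M\to\infty$.

\section{Local results}\label{local}

In the first two lemmas, $F_\ell$ is a non-archimedean local field with integers $\OO_\ell$, uniformiser $\varpi$ and residue field of order $q$ prime to $p$. The additive character is unramified.

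\subsection{Test vectors}

Put $m(a)=\operatorname{diag}(a,1)$. Let $W^0$ be the normalised spherical Whittaker function of an unramified generic representation of $\PGL_2(F_\ell)$ with Satake parameters $x^{\pm1}$. Put
\[W^1=(1-q^{-1/2}x\,m(\varpi)^{-1})(1-q^{-1/2}x^{-1}m(\varpi)^{-1})W^0,\qquad
W^\flat=-\begin{pmatrix}1&\varpi^{-1}\\0&1\end{pmatrix}W^1 .\]

\begin{lemma}\label{hecke}
$W^\flat$ is fixed by $m(1+\varpi\OO_\ell)$, and its trace to $m(\OO_\ell^\times)$ is $W^1$. If $1+\varpi\OO_\ell$ has volume one, its zeta integral against a character of conductor $\varpi$ is minus the Gauss sum.
\end{lemma}
\begin{proof}
In the Kirillov model $W^1$ is the characteristic function of $\OO_\ell^\times$.
\end{proof}

\subsection{The Weil representation}

The Weil representation of $\GL_2\times\GL_N$ acts on Schwartz functions of $X=(X_1,X_2)\in M_{2\times2}\times M_{2\times(N-2)}$ by
\[\omega(g,h)\Phi(X)=|\det g|^{-N/2}|\det h|\,\Phi(g^{-1}Xh).\]
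Let $\Phi^0$ be the characteristic function of the integral matrices. For a character $\psi$ of $(\OO_\ell/\varpi)^\times$ put
\[\Phi_\psi(X)=\psi(\det X_1)\,1_{\GL_2(\OO_\ell)}(X_1)\,\Phi^0(X).\]
A vector has \emph{type $\psi$} if the parahoric subgroup of $\GL_N$ with blocks $(2,N-2)$ acts on it through $\psi\circ\det$ of the first block. For example, $\Phi_\psi$ has type $\psi$.

\begin{lemma}\label{weil}
(a) $\langle\omega(g,1)\Phi_\psi,\Phi_\psi\rangle=(1-q^{-1})(1-q^{-2})\,\psi(\det g)^{-1}1_{\GL_2(\OO_\ell)}(g)$.

(b) $\Phi_1$ is obtained from $\Phi^0$ by a spherical Hecke operator of the block $\GL_2\subseteq\GL_N$. Its Satake transform is $(1-q^{-1/2}x_1^{-1})(1-q^{-1/2}x_2^{-1})$.

(c) Let $\psi\ne1$. In an irreducible representation, the vectors of type $\psi$ form a space of dimension at most one. If it is non-zero, the Langlands parameter has no monodromy, and inertia acts through $\psi^{\oplus2}\oplus1^{\oplus(N-2)}$.
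\end{lemma}
\begin{proof}
Part (a) is immediate. Part (b) is M\"obius inversion over the lattices between $\varpi\OO_\ell^2$ and $\OO_\ell^2$ that contain the rows of $X_1$.

In (c), the characters $\psi$ and $1$ are distinct. So parabolic induction from $\GL_2\times\GL_{N-2}$ is an equivalence onto the relevant Bernstein component. It identifies vectors of type $\psi$ with spherical vectors twisted by $\psi$ in the first factor.
\end{proof}

\subsection{Decomposition groups above $p$}

\begin{lemma}\label{decomp}
The decomposition group in $\Gamma$ of each $\p|p$ has rank at least $2$.
\end{lemma}
\begin{proof}
If $\p$ is inert over $F$, this already holds for inertia. Suppose that $\p$ is split, and write $N_\p$ for the norm from $K_\p$ to $\QQ_p$. There is a cyclotomic $\lambda^+:\Gamma\to\QQ_p$ with local component $\log_pN_\p$. There is an anticyclotomic $\lambda^-$ equal to $\log_pN_\p-\log_pN_{\bar\p}$ on the units above $p$. The difference $\lambda^+-\lambda^-$ is unramified at $\p$.

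Let $x$ generate a power of $\p$. By the product formula, the $\p$-component of the difference takes the value $\log_pN_\p(x/\bar x)$ at $x$. The algebraic number $N_\p(x/\bar x)$ has complex absolute value $1$ and is not a $p$-adic unit. So it is not a root of unity times a power of $p$, and its logarithm is non-zero.
\end{proof}

\section{Cohomology classes and global measures}\label{cohom}

\subsection{Global measures}

For any finite set $Q$ of primes with characters $\psi_w$ as in section \ref{aux}, put $\Delta_Q=(\ZZ/p^M)^Q$.

\begin{proposition}\label{measures}
For $k\in\KK\cup\{2\}$ there are elements $\mu_{k,Q}\in\Lambda[\Delta_Q]$ with the following properties.

(a) $\mu_{2,\varnothing}$ is $L_p(E/K)$, up to a non-zero constant and an element of $\Gamma$.

(b) $\mu_{k,Q}\to\mu_{2,Q}$ as $k\to2$, uniformly in $Q$ and $M$.

(c) The image of $\mu_{k,Q}$ in $\Lambda[\Delta_{Q-\{w\}}]$ is $\det(1-[\Fr_w]\rho_k(\Fr_w))\,\mu_{k,Q-\{w\}}$.

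(d) Let $\chi$ be $k$-critical. There is a constant $C(k,\chi)$ such that, for every system and every primitive $\psi$,
\[\mu_{k,Q}(\chi\psi)=C(k,\chi)\prod_iq_{w_i}\cdot L^{S\cup Q}(\tfrac12,\pi_{k,K}\otimes\chi\psi).\]
\end{proposition}
\begin{proof}
We use modular symbols with values in distributions, as in \cite{BW1}. Let $Y$ be the locally symmetric space of $\PGL_2/K$ with Iwahori level at $p$ and tame level the tame conductor of $\pi_K$. Integral statements refer to a fixed neat cover. Let $\mathcal D$ be the module of $\ZZ_p[[x]]$-valued measures on $\OO_K\otimes\ZZ_p$, with the weight action of our family. The ordinary part of $R\Gamma_c(Y,\mathcal D)$ is a perfect complex, and its fibre at $k$ is the classical ordinary cohomology \cite{Hi2}.

Localise at the characteristic zero prime given by $\pi_K$. The fibre then has no cohomology below degree $d$, and a line in degree $d$. Hence the localised $H^d$ is torsion free and its reduction embeds in that line. It is non-zero, since the $\pi_{k,K}$ occur in degree $d$ for infinitely many $k$. Clearing denominators, we get an eigenclass in $H^d_c(Y,\mathcal D)$ for the base change of the family, with non-zero specialisation in weight $2$.

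At each $w\in Q$ apply to this class the operator taking $W^0$ to $W^\flat$. Its coefficients lie in $\ZZ_p[[x]]$. Evaluation on the cycles of the diagonal torus gives a $\ZZ_p[[x]]$-valued measure on the ray class group modulo $p^\infty\prod_{w\in Q}w$. No denominators arise, because the cycles are integral and the $U_\p$-eigenvalues are units. Push this measure to $\Gamma\times\Delta_Q$ and specialise at $k$.

Then (b) is clear, and (c) follows from the trace relation in lemma \ref{hecke}. The value at a critical algebraic character is a global Hecke integral, hence a product of local zeta integrals. In weight $2$ this gives \eqref{interp}, and so (a). In (d), the integrals at $S$ and at infinity do not depend on $\psi$. The Gauss sums at $w_i$ and $\bar w_i$ have product $q_{w_i}$.
\end{proof}

From now on we normalise $L_p(E/K)=\mu_{2,\varnothing}$.

\subsection{Exceptional zeros}

For a system of weight $k$ put
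\[\LL_k=\lim_M\mu_{k,Q_M}(\Psi)\in\Lambda[[t_{-1},\dots,t_h]].\]

\begin{lemma}\label{order}
The series $\LL_k$ has no terms of degree less than $4h$. Its restriction to $t_1=\dots=t_h=0$ is $((1+t_{-1})(1+t_0)-1)^{4h}$ times a series with constant term $\det(1-\rho_k(g_0))^4\mu_{k,\varnothing}$.
\end{lemma}
\begin{proof}
Introduce first a separate variable of degree $2$ for each $w\in Q'$. In the limit, the Euler factor at such a $w$ in proposition \ref{measures}(c) is $(1-\Psi(\Fr_w))^2$. It has no terms of degree less than $2$.

We claim that the series formed with a subset $I\subseteq Q'$ has no terms of degree less than $2|I|$. This is clear for monomials divisible by all the variables of $I$. For the others it follows by induction from (c). Specialising to $\Psi$ gives the first assertion, and (c) gives the second.
\end{proof}

We write $\LL_k^*$ for the part of $\LL_k$ of degree $4h$.

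\subsection{Selmer complexes and regulators}

Let $\chi\in\XX$ and $W=V_k\otimes\chi^{-1}$. We use Nekov\'a\v r's Selmer complexes \cite{Ne1}, with the condition $V_k^+$ above $p$, the unramified condition at the other primes of $S$, and no condition at $Q$. They have Euler characteristic zero. After inverting $p$, their cohomology lies in degrees $1$ and $2$. For reasons of weight, $W$ has no local cohomology at the primes of $S$ not above $p$, so the conditions there may also be dropped.

Given a system, let $Z$ be $H^1$ of the limit complex for $W$. In the limit $q_w=1$ for $w\in Q$, and the local cohomology is computed by the Koszul complex of $\Fr_w-1$ and $\tau_w-1$. It vanishes for $w\notin Q'$.

For $w\in Q'$, Frobenius acts on $W$ by a non-trivial unipotent element $u_w$. The local $H^2$ is the line $W/(u_w-1)W$. A class $z$ in the local $H^1$ has two coordinates
\[z(\tau_w),\quad (u_w-1)z(\Fr_w)\ \in\ W^{u_w}.\]
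By duality the global $H^2$ surjects onto the sum of the local ones. Hence $\dim Z\ge2h$. Put $t_{w_i}=t_i$ and $t_{\bar w_i}=-t_i$.

\begin{defi}
If $\dim Z=2h$, the \emph{regulator} $\R_k(\chi)$ is the determinant on $Z$ of
\[z\longmapsto\bigl(y^2z(\tau_w)-t_w(u_w-1)z(\Fr_w)\bigr)_{w\in Q'} .\]
Otherwise $\R_k(\chi)=0$. It is a homogeneous polynomial of degree $4h$, defined up to a non-zero scalar.
\end{defi}

Over the localisation $\Ss_\fa$, the limit complex for $W\otimes\Psi^{-1}$ is represented by a square matrix $\partial$ of size $\dim Z$ with entries in $\fa$. Put $\mathbf D=\det\partial$.

\begin{lemma}\label{det}
$\mathbf D$ has no terms of degree less than $4h$, and its part of degree $4h$ is $\R_k(\chi)$.
\end{lemma}
\begin{proof}
Localisation at $w\in Q'$ sends $\partial z$ to $(\Fr_w-1)z(\tau_w)-(\tau_w-1)z(\Fr_w)$. Apply the adjugate of $\Fr_w-1$, and then a projection $W\to W^{u_w}$. Modulo $\fa$ this identifies the local $H^2$ with $W^{u_w}$. By the surjectivity on $H^2$, the resulting $2h$ linear forms can be taken as rows of $\partial$.

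Up to terms of higher degree, $\det(\Fr_w-1)=y^2$ and $\tau_w-1=-t_w$, and the adjugate is $1-u_w$. So these rows begin with the linear forms that define $\R_k(\chi)$. Any further row has entries in $\fa$.
\end{proof}

\subsection{Choice of the auxiliary primes}

Let $C_0$ be the Selmer complex of $T_pE\otimes\Lambda$, where $G_K$ acts on $\Lambda$ by the inverse tautological character and there are no auxiliary primes. Let $\chi_0$ be a closed point of $\operatorname{Spec}\Lambda[1/p]$, with local ring $A$. Then $C_0\otimes A$ is represented in degrees $1,2$ by a matrix $\Theta:A^r\to A^r$ vanishing at $\chi_0$.

Given a system of weight $2$, enlarge the condition at each $w\in Q'$ from the unramified one to $\tau_{\le1}R\Gamma(K_w,\cdot)$. The local cohomology is free over $A$, since the $g_i$ are trivial in $\Gamma$. So the new complex is
\[(\Theta,\beta):A^r\oplus A^{Q'}\longrightarrow A^r,\]
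with additional coordinates $z(\tau_w)$. Write the coordinates $(u_w-1)z(\Fr_w)$ as a matrix $(\alpha,C)$. Put $T=\operatorname{diag}(t_w)$ and
\[\FF=\det\begin{pmatrix}\Theta&\beta\\-T\alpha&y^2-TC\end{pmatrix}\in A[y,t_1,\dots,t_h].\]
The coefficient of $y^{4h}$ is $\det\Theta$. At every $\chi\in\XX$ in a Zariski neighbourhood of $\chi_0$, the kernel of $(\Theta,\beta)$ is $Z$. Hence $\FF(\chi)=\R_2(\chi)$ up to a non-zero scalar.

\begin{proposition}\label{choice}
Let $P$ be a height one prime of $\Lambda[1/p]$. There are a point $\chi_0$ on its zero locus and a datum of weight $2$ with the following property. For every system, $\FF$ is not divisible by $P^2$, and it is not divisible by $P$ unless $\gamma^2-1\in P$.
\end{proposition}
\begin{proof}
Put $W=V_2\otimes\chi_0^{-1}$. By lemma \ref{decomp}, and because $d\ge2$, the following conditions exclude only a closed set of codimension at least two:
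\begin{itemize}
\item $V_2/V_2^+\otimes\chi_0^{\pm1}$ has no local invariants above $p$;
\item $\chi_0^2\ne1$ and $\chi_0\neq\chi_0^c$ on $G_K$.
\end{itemize}
We impose them. The Selmer groups of $W$ and $W^*(1)$ are then $r$-dimensional spaces of global classes. We have
\[\FF|_{y=1}=\det(1-TC)\det\Xi,\qquad \Xi=\Theta+\beta(1-TC)^{-1}T\alpha .\]
By Poitou--Tate duality the target of $\Theta$ at $\chi_0$ is dual to the Selmer group of $W^*(1)$, and $\beta$ is dual to localisation. So at $\chi_0$ the linear part of $\Xi$ is the bilinear form
\begin{equation}\label{form}
(z,z^*)\longmapsto\sum_{w\in Q'}\kappa_wt_w\bigl\langle(u_w-1)z(\Fr_w),\,z^*(\Fr_w)\bigr\rangle .
\end{equation}
Here the $\kappa_w$ are non-zero normalising constants, and $\kappa_{\bar w}=\pm\kappa_w$ by conjugation.

Put $H_1=H\cap\ker\rho_2$. The group $H/H_1$ is open in $\SL_2(\ZZ_p)$ and has no cohomology with coefficients in $W$. Thus restriction of global classes to $H_1$ is injective. Fix $u\in H$ with $\rho_2(u)$ unipotent and non-trivial. We shall take $g_i\in uH_1$ for $i\ge1$, and any permitted $g_0$.

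\smallskip
{\it Case 1:} $\gamma^2-1\notin P$.\\
We may assume $\chi_0\chi_0^c\ne1$. Then $W$, $W^*(1)$ and their $c$-conjugates are absolutely irreducible and pairwise non-isomorphic. Evaluate bases of the two Selmer groups at $g$ and $cgc^{-1}$, for $g\in H_1$. By semisimplicity the values span the whole target. They form a $\ZZ_p$-module, so they are Zariski dense in it.

Take $h=r$. For each choice of the signs $\kappa_{\bar w}/\kappa_w$, the determinant of \eqref{form} is a non-zero polynomial in these values. Indeed, we can make the terms at the $\bar w_i$ zero and those at the $w_i$ the diagonal matrix units. So the $g_i$ can be chosen with $\det\Xi\neq0$ at $\chi_0$.

\smallskip
{\it Case 2:} $\gamma^2-1\in P$.\\
Now $\chi_0^c=\chi_0^{-1}$, and we can take $\chi_0$ with values in $\ZZ_p^\times$. Deform it in the cyclotomic direction over $\QQ_p[s]/s^2$. It suffices to make $\det\Xi$ non-zero over this ring.

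Conjugation by $c$, together with $s\mapsto-s$, identifies the Selmer group with the dual Selmer group. Write $a_i(z)$ and $a_i'(z)$ for the coordinates $(u_w-1)z(\Fr_w)$ at $w_i$ and $\bar w_i$. The terms of \eqref{form} with index $i$ become
\[t_i\bigl(\kappa_i\,a_i(z)\overline{a_i'(z')}+\kappa_i'\,a_i'(z)\overline{a_i(z')}\bigr),\qquad\kappa_i,\kappa_i'\in\QQ_p^\times,\]
where the bar means $s\mapsto-s$. As in case 1, the values of independent classes at $g$ and $cgc^{-1}$, for $g\in H_1$, span the whole target. This remains true if one of the classes is lifted modulo $s^2$, because the deformation of $W$ is non-split. As the coefficient field is $\QQ_p$, the values fill an open lattice. After replacing $u$ by a power, we can therefore prescribe $a_i$ and $a_i'$ on these classes up to a common non-zero scalar.

Choose a basis $z_1,\dots,z_r$ of the Selmer group at $s=0$. For $i\le r/2$ let $a_i,a_i'$ be the coordinate functions with indices $2i-1$ and $2i$. Then the upper left minor of $\Xi$ of size $2\lfloor r/2\rfloor$ is non-zero at $s=0$. This settles the case of even $r$.

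Let $r$ be odd, and write $\Theta=s\Theta'$. The left and right kernels of the bilinear form $\Theta'$ both consist of the classes that lift modulo $s^2$. If $\Theta'$ is non-degenerate, it is not alternating. Choose the basis with $\Theta'(z_r,z_r)\neq0$. The last row and column of $\Xi$ are then divisible by $s$, and the corner entry is $s\Theta'(z_r,z_r)$. So $\det\Xi\ne0$.

If $\Theta'$ is degenerate, choose $z_r$ in its kernel and lift it. Use the lift and its conjugate to define the last column and row. Let the $a_i,a_i'$ with $i\le r/2$ vanish on the lift. Add one more index $h$, with $a_h(z_r)=1$ and $a_h'(z_r)=1+s$. The last row and column of $\Xi$ are now divisible by $t_h$. Modulo $t_h^2$ the corner entry is
\[t_h\bigl(\kappa_h(1-s)+\kappa_h'(1+s)\bigr)\ne0 .\]
Again $\det\Xi\neq0$.
\end{proof}

\section{Theta lifts and congruences}\label{theta}

Fix $k\in\KK$ and a $k$-critical character $\chi=\xi\N^j$ with $\mu_{k,\varnothing}(\chi)\neq0$. Put $N=2j+2\ge6$. Let $G$ be the unitary group of the standard positive definite form on $K^N$, and $G_2\subseteq G$ that of the first two coordinates. Let $G'=\mathrm U(1,1)$.

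\subsection{Automorphic forms on definite unitary groups}

We use two known results.

\begin{theorem}[{\cite[Cor.~5.3]{La}, \cite[\S2]{Gu}, \cite{CH,Ca}}]\label{galois}
An automorphic representation $\Pi$ of $G$ or $G_2$ has a base change to $K$ of the form $\boxplus_i\,\Pi_i\boxtimes[n_i]$, with $\Pi_i$ cuspidal and conjugate self-dual. It is compatible with local base change at archimedean places, at split places, and where the group and $\Pi$ are unramified.

There is a semisimple representation $\rho_\Pi$ of $G_K$, de Rham above $p$, which corresponds at all finite places to the twist of the base change by $|\det|^{1/2}$. Its Hodge--Tate weights are determined by $\Pi_\infty$. The $i$-th summand contributes pure pieces of weights $-n_i,-n_i+2,\dots,n_i-2$.
\end{theorem}

Since $N$ is even, we can form theta lifts with trivial splitting characters.

\begin{theorem}[{\cite[\S\S9--10]{Ya}}]\label{yamana}
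Let $\Pi$ be an automorphic representation of $G$, not a character, whose partial standard L-function has a pole at $(N-1)/2$. Then $\Pi$ has a non-zero cuspidal theta lift to the unitary group of some skew-hermitian plane. Whether the lift to a given plane is non-zero depends only on the isomorphism class of $\Pi$.
\end{theorem}

\subsection{The theta lifts}

An element of $G'$ is a product $gz$ with $g\in\GL_2$, $z\in K^\times$ and $z\bar z\det g=1$. In the restriction of $\pi_k\boxtimes\xi$ to $G'$, choose an irreducible constituent $\tau$ with a holomorphic vector $f$ of weight $k$, spherical above $p$ and outside $S$.

All local theta lifts of $\tau$ to $G$ are non-zero. At finite places we are in the stable range. At infinite places we use \cite{KV}, and take for $\Phi_v$ the Gaussian times a harmonic polynomial whose two degrees are $(k-N)/2\pm m_v$. Above $p$ and outside $S$ we take the characteristic function of the standard lattice. At the remaining places we take any $\Phi_v$ with non-zero doubling integral.

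Let $\varphi$ be the theta lift of $f$. We are in the convergent range of Rallis' inner product formula \cite{Li}, whose unramified local factors are
\begin{equation}\label{rallis}
\frac{L_v(\frac12,\pi_{k,K}\otimes\chi)}{\zeta_{F,v}(N)\,L_v(N-1,\eta_{K/F})}.
\end{equation}
Their product converges absolutely, so $\varphi\neq0$. By Howe duality \cite{GT}, $\varphi$ generates an irreducible representation.

\begin{lemma}\label{sigma}
We can choose $\Phi_{v_1}$ and $\Phi_{v_2}$ so that $\varphi|_{G_2(\Ad_F)}$ has a non-zero component in an automorphic representation $\sigma$ which is supercuspidal at $v_1$.
\end{lemma}
\begin{proof}
The local lift at $v_1$ is induced from the parabolic subgroup with blocks $(2,N-2)$. The group $G_2(F_{v_1})=\GL_2(F_{v_1})$ acts freely and properly on the set of planes in the Grassmannian for which $X_1$ and $X_2$ both have rank two. So the local lift contains $C_c^\infty(\GL_2(F_{v_1}))$. We may therefore assume that $\varphi$ is fixed by the idempotent of a supercuspidal component of this group.

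The determinant of $G_2$ is surjective, and the derived group of $G$ satisfies strong approximation with respect to $v_2$. Hence some translate of $\varphi$ by $G(F_{v_2})$ is non-zero on $G_2(\Ad_F)$.
\end{proof}

Fix such a $\sigma=\sigma(k,\chi)$. The representation $\rho_\sigma$ is irreducible and unramified outside $S$. By the branching law at infinity, its two Hodge--Tate weights at any embedding differ by an integer in $[1,k-N+1]$. For the rest of this section fix a system of weight $k$ such that
\begin{equation}\label{good}
\rho_\sigma(g_i)\text{ has no eigenvalue }1\qquad(0\le i\le h).
\end{equation}
Put $\LL=\LL_k(\chi)\in\Ss$. It is non-zero by lemma \ref{order}, so $C(k,\chi)\ne0$.

For a character $\psi$ of $\Delta_M$ put $f_\psi(gz)=f(gz)\psi(z)$. At each prime $\ell$ of $F$ below $Q$, replace $\Phi^0$ by the function $\Phi_{\psi^{\pm1}}$ of lemma \ref{weil} that has the same $\GL_2(\OO_\ell)$-type as $f_\psi$. Let $\varphi_\psi$ be the lift of $f_\psi$ for these data. Its level is parahoric at $Q$, hyperspecial above $p$, and fixed at $S$.

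Normalise measures so that the level group has volume one. The index of the parahoric subgroup is
\[q^{2N-4}\frac{(1-q^{-N})(1-q^{1-N})}{(1-q^{-1})(1-q^{-2})}.\]
For primitive $\psi$, lemma \ref{weil}(a), \eqref{rallis} and proposition \ref{measures}(d) therefore give
\begin{equation}\label{norm}
\langle\varphi_\psi,\varphi_\psi\rangle=C'\prod_iq_{w_i}^{2N-5}\cdot\mu_{k,Q}(\chi\psi),
\end{equation}
with $C'\ne0$ independent of $M$ and $\psi$. By the unramified theta correspondence, the Galois representation of $\varphi_\psi$ is
\[\rho_\psi=V_k\otimes(\xi\psi)^{-1}\ \oplus\ \N^{1-j}\oplus\N^{2-j}\oplus\dots\oplus\N^{j}.\]
If the conventions for the Weil representation require it, we invert $\xi$ and $\psi$ in the definition of $f_\psi$. This does not change the L-values.

\subsection{The congruence ideal}

Consider the pairs $(\Pi,\psi)$ where $\psi$ is primitive and $\Pi$ is an automorphic representation of $G$ with the same archimedean component and residual Galois representation as $\varphi_\psi$, containing a vector of the same level and type. Let $\mathbb T_M\subseteq\prod_{(\Pi,\psi)}\overline{\QQ}_p$ be the $\Ss_M$-algebra generated by the spherical Hecke operators at split primes outside $S\cup Q$. It contains the coefficients of the characteristic polynomials of $(\rho_\Pi(g))_\Pi$ for all $g\in G_K$. The theta lifts define a homomorphism $\theta:\mathbb T_M\to\Ss_M$. Let $J_M\subseteq\mathbb T_M$ be the ideal of elements that vanish at every pair with $\rho_\Pi\not\cong\rho_\psi$.

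\begin{proposition}\label{cong}
There is an $\mathbf A\in\Ss-\fa$ such that $\mathbf A\cdot\lim_M\theta(a_M)\in\LL\Ss$ for every sequence $a_M\in J_M$.
\end{proposition}
\begin{proof}
Call a function of $\psi$ \emph{integral} if it is given by an element of $p^{-b}\overline{\ZZ}_p[\Delta_M]$ with $b$ independent of $M$.

\smallskip
{\it Step 1: for fixed $x\in G(\Ad_F)$, the functions $\varphi_\psi(x)$ and $\overline{\varphi_\psi(x)}$ are integral.}\\
The integrand defining $\varphi_\psi(x)$ is invariant under a fixed compact open subgroup of $G'$. So the integral is a fixed finite sum. Each term is a value of $\psi$ times the Petersson product of a fixed form with a holomorphic Hilbert theta series of weight $k$ and fixed level.

On this finite-dimensional space, the Petersson product is a fixed linear combination of Fourier coefficients. These are finite sums of values of the harmonic polynomial, at vectors in a fixed $p$-adic lattice, times values of the Schwartz function. At $\ell$, the Schr\"odinger model differs from the model of lemma \ref{weil} by a partial Fourier transform, which preserves $p$-integrality. So the Fourier coefficients are integral. The same argument applies to the complex conjugate data.

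\smallskip
{\it Step 2: there are $x,x'$ such that $\varphi_1(x)\overline{\varphi_1(x')}$ has bounded valuation.}\\
By lemma \ref{weil}(b), $\varphi_1|_{G_2}$ is obtained from $\varphi|_{G_2}$ by spherical Hecke operators. So it lies in a fixed finite-dimensional space. Its $\sigma$-component is that of $\varphi|_{G_2}$ multiplied by a number tending to $\prod_i\det(1-\rho_\sigma(g_i)^{-1})$. This limit is non-zero by \eqref{good}.

Every linear form on the space is a finite combination of evaluations. Hence $\varphi_1(x)$ has bounded valuation along the ultrafilter for some fixed $x$. The same argument with the contragredient of $\sigma$ gives $x'$.

\smallskip
{\it Step 3: multiplicity one.}\\
Suppose that $\rho_\Pi\cong\rho_\psi$. Then the partial L-function of $\Pi$ has a pole at $(N-1)/2$. By theorem \ref{yamana}, $\Pi$ is the lift of a representation of a unitary group in two variables, with the same base change as $f_\psi$. The local components of that representation at $S$ lie in finitely many finite packets \cite[Ch.~11]{Ro}, and these do not depend on $\psi$. So $\Pi_S$ lies in a finite set independent of $M$ and $\psi$. The other components of $\Pi$ are determined by theorem \ref{galois}.

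If $\Pi$ is isomorphic to the representation generated by $\varphi_\psi$, then every automorphic realisation of it has a non-zero lift to $G'$, by theorem \ref{yamana}. By Howe duality, lifting thus embeds its multiplicity space in that of the representation generated by $f_\psi$. The latter is one-dimensional \cite[Ch.~11]{Ro}.

\smallskip
{\it Step 4: the kernel function.}\\
Choose a test function at $S\cup\infty$ which projects onto the local vector of $\varphi$ and kills the other members of the finite set. Lift $a_M$ to an integral Hecke operator that kills all other residual eigensystems. Combine the two with the projector onto the type at $Q$, and call the result $e_\psi$. By step 3 and lemma \ref{weil}(c), $e_\psi$ acts as $\theta(a_M)(\psi)$ times the orthogonal projector onto $\varphi_\psi$. Hence
\[\sum_{g\in G(F)}e_\psi(x^{-1}gx')=\theta(a_M)(\psi)\,\frac{\varphi_\psi(x)\overline{\varphi_\psi(x')}}{\langle\varphi_\psi,\varphi_\psi\rangle}\]
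for primitive $\psi$. The left side is integral. Indeed, the archimedean factor is a fixed polynomial in $g$, and $g$ stays in a fixed compact set above $p$.

By \eqref{norm} and steps 1 and 2, we get $\theta(a_M)A_M\in\mu_{k,Q}(\chi\Psi)\,(\Ss_M\otimes\overline{\ZZ}_p)$. Here $A_M\in\overline{\ZZ}_p[\Delta_M]$ is independent of $a_M$, and its augmentation has bounded valuation. Expand its coefficients in an $\OO$-basis of the integers of a finite extension. A suitable coordinate is an element of $\OO[\Delta_M]$ with the same two properties. Let $\mathbf A$ be the limit of these elements.
\end{proof}

\subsection{Ribet's method}

\begin{proposition}\label{ribet}
$\LL$ divides $\mathbf D$ in $\Ss_\fa$. In particular, $\R_k(\chi)$ is a scalar multiple of $\LL_k^*(\chi)$.
\end{proposition}
\begin{proof}
The second assertion follows from the first by lemmas \ref{order} and \ref{det}. Let $P\subseteq\fa$ be a height one prime containing $\LL$. By lemma \ref{order}, $P$ contains none of the variables $t_i$. (This is why we use two primes with Frobenius $g_0$.) By proposition \ref{cong}, it suffices to find $a_M\in J_M$ such that $\lim\theta(a_M)$ is $\mathbf D$ times a unit of $\Ss_P$.

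\smallskip
{\it Step 1: a Galois module.}\\
Choose $\delta$ in the closed subgroup of $G_K$ generated by the inertia groups above $p$. Then $\Psi(\delta)=1$. We require that the eigenvalues $\lambda_1,\dots,\lambda_N$ of $\rho_\psi(\delta)$ be distinct. We also require that, among the crystalline characters whose Hodge--Tate weights occur in $\rho_\psi$, the value at $\delta$ determine the weights. These are finitely many conditions, each satisfied by a Zariski generic element near $1$. Number the eigenvalues so that $\lambda_1,\lambda_2$ belong to $V_k\otimes\xi^{-1}$ and $\lambda_N$ belongs to $\N^j$.

Let $\widetilde{\mathbb T}_M=\mathbb T_M[X_1,\dots,X_N]$ be the universal splitting algebra of the characteristic polynomial of $\delta$. Its points are the pairs $(\Pi,\psi)$ with an ordering of the eigenvalues. Extend $\theta$ by $X_i\mapsto\lambda_i$. Let $R_M$ be the image of $\widetilde{\mathbb T}_M[G_K]$ in the product of the matrix algebras at the points where the $X_i$ are distinct. Put
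\[e_i=\prod_{i'\ne i}(\delta-X_{i'}),\qquad U_M=R_Me_N .\]
The image of $G_K$ is an extension of a finite group of bounded order by a pro-$p$ group. It has a bounded number of generators, since $|Q|$ is fixed. By Shirshov's height theorem, $R_M$ and $U_M$ have a bounded number of generators over $\widetilde{\mathbb T}_M$.

Let $U$ be the limit of the $U_M\otimes_\theta\Ss_M$, localised at $P$. After scaling by constants, the $e_i$ act on $U$ as orthogonal idempotents with sum $1$. The matrix identity $e_ixe_i=\tr(e_ix)e_i$ gives on $U$
\begin{equation}\label{gma}
e_ixe_i=\rho_\Psi(x)_{ii}\,e_i,\qquad e_ixe_{i'}x'e_i=\rho_\Psi(x)_{ii'}\,\rho_\Psi(x')_{i'i}\,e_i
\end{equation}
for $x,x'$ in the group algebra. So $U'=(1-e_N)U$ is a submodule. Let $u_0\in U$ be the image of $e_N$. The cocycle
\[z(g)=\N^{-j}(g)\,gu_0-u_0\]
vanishes at $\delta$, and its values generate $U'$ over $\Ss_P$. Its class is therefore non-zero in every non-zero quotient of $U'$.

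We note two local properties. First, by lemma \ref{weil}(c), an inertia element $\tau$ at $Q$ satisfies $(\tau-1)(\tau-\Psi(\tau)^{-1})=0$ on $U$. Second, the $U_M$ are lattices in representations that are crystalline above $p$, with bounded weights. By Liu's theorem \cite{Liu}, a lattice is crystalline if all its finite quotients are subquotients of such representations. So, before localising at $P$, every subquotient of the limit that is finite over $\OO$ is crystalline after inverting $p$.

\smallskip
{\it Step 2: $e_1U$ generates $U'$ as a Galois module.}\\
Otherwise $U'$ has a simple quotient killed by $e_1$. By \eqref{gma} and the irreducibility of $V_k$, it is a line over the residue field of $P$, with character $\N^{j-m}$ for some $m\ge1$. Then $z$ gives a non-split extension of $\N^j$ by $\N^{j-m}$.

This extension is unramified at $Q$, by the first local property and because $t_i\notin P$. Specialise it at a sufficiently general closed point of $(\Ss/P)[1/p]$. We obtain a non-zero class in $H^1(G_{K,S},\overline{\QQ}_p(-m))$ which is crystalline above $p$. It is locally trivial at $S$, since $\overline{\QQ}_p(-m)$ has no crystalline classes above $p$ and no local $H^1$ elsewhere. By Poitou--Tate duality, this contradicts Soul\'e's theorem \cite{So} that $H^2(G_{K,S},\QQ_p(m+1))=0$.

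\smallskip
{\it Step 3: $\mathbf D\in\Fitt(B)$, where $B=e_1U$.}\\
Divide $U'$ by the Galois submodule generated by the $e_iU'$ with $i\ge3$. By step 2 and \eqref{gma}, that submodule is killed by $e_1$. By \eqref{gma} again, the quotient is $V_k\otimes(\xi\Psi)^{-1}\otimes B$. So $z$ defines a class with coefficients in $W\otimes\Psi^{-1}\otimes B$, where $W=V_k\otimes\chi^{-1}$.

This class satisfies the Selmer condition above $p$. To see this, clear denominators, so that $B$ is replaced by a finitely generated $\Ss$-module $B_0$. Since $\Psi$ is trivial at $\p$, the obstruction lies in $H^1(K_\p,W/W^+)\otimes B_0$. Its image in each finite-dimensional quotient of $B_0[1/p]$ is crystalline. That image is zero, because $W/W^+$ has only negative cyclotomic weights. These quotients separate the elements of $B_0[1/p]$, so the obstruction vanishes.

The class thus comes from an element of $\ker(\partial\otimes B)$, that is, from a homomorphism $\operatorname{coker}({}^t\partial)\to B$. This homomorphism is surjective, since the class survives in every non-zero quotient of $B$. Hence $\mathbf D\in\Fitt(B)$.

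\smallskip
{\it Step 4: construction of $a_M$.}\\
Consider the $\widetilde{\mathbb T}_M$-modules
\[U_M\Big/\sum_{i\ne1}e_iU_M\qquad\text{and}\qquad U_M\big/\bigl(\widetilde{\mathbb T}_Me_N+R_Me_1U_M\bigr).\]
After applying $\theta$, their limits at $P$ are $B$ and $0$. So there are elements $b_M$ in the product of their Fitting ideals such that $\lim\theta(b_M)$ is $\mathbf D$ times a unit of $\Ss_P$. We now multiply $b_M$ by a bounded number of elements whose images under $\theta$ are fixed non-zero constants.

First multiply by the discriminant of the $X_i$. At any point where $b_M\ne0$, both modules vanish, so the $X_N$-eigenline of $\delta$ is $G_K$-stable. Its character is crystalline, which leaves finitely many possible values for $X_N$. After multiplying by a fixed polynomial in $X_N$, only the value $\lambda_N$ remains. The character is then a finite order twist of $\N^j$.

This character has weight $2-N$. By theorem \ref{galois}, some $n_i$ is $N-2$ or $N$, and $N$ is excluded by the Hodge--Tate weights. Thus
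\[\rho_\Pi=\rho'\otimes\psi^{-1}\ \oplus\ \eta\otimes(\N^{1-j}\oplus\dots\oplus\N^j),\]
with $\eta$ of finite order and $\rho'$ two-dimensional and automorphic of fixed weight. By lemma \ref{weil}(c), $\rho'$ and $\eta$ are unramified at $Q$. They are crystalline above $p$. At the other primes of $S$, their Swan conductors are bounded by the residual representation. So $(\rho',\eta)$ belongs to a finite list independent of $M$.

For each member of the list that does not give $\rho_\psi$, choose an element of $G_{K,S}$ whose trace distinguishes it from $(V_k\otimes\xi^{-1},1)$. Lift this element to $g\in G_K$ with $\Psi(g)=1$. Multiply $b_M$ by $\tr(g)$ minus the trace belonging to that member. Now $b_M$ vanishes wherever $\rho_\Pi\not\cong\rho_\psi$.

Finally multiply by $\prod_{i\neq i'}(X_i-\lambda_{i'})$, which kills the other orderings at the theta lifts. Let $a_M$ be the trace of the result to $\mathbb T_M$. Then $a_M\in J_M$, and $\lim\theta(a_M)$ is as required.
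\end{proof}

\section{$p$-adic L-functions of elliptic curves}\label{result}

\subsection{Passage to weight two}

\begin{lemma}\label{approx}
Let $(g_i)$ be a datum of weight $2$. For large $k\in\KK$ there are data $(g_i^{(k)})$ of weight $k$, converging to $(g_i)$, which satisfy \eqref{good} for all the representations $\sigma(k,\chi)$.
\end{lemma}
\begin{proof}
Let $H'$ be the intersection of $H$ with an open normal subgroup of $G_{K,S}$. The group $\rho_2(H')$ contains a principal congruence subgroup of $\SL_2(\ZZ_p)$. By the Frattini argument, $\rho_k(H')$ contains the same subgroup for large $k$. So there is a $g_i'\in g_iH'$ with $\rho_k(g_i')=\rho_2(g_i)$.

Put $H''=H'\cap\ker\rho_k$. On the Lie algebra of any $p$-adic Lie quotient of $G_{K,S}/H''$, the constituents of the adjoint action are among $1$, $\N$ and $\operatorname{ad}^0\rho_k$. For the projective image of $\rho_\sigma$, the constituents are a non-trivial quadratic character if $\rho_\sigma$ is dihedral, and conjugates of $\operatorname{ad}^0\rho_\sigma$ otherwise. The two lists are disjoint, by Hodge--Tate weights, since $k-N+1<k-1$. So $H''$ has open image in the projective image of $\rho_\sigma$.

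On $H$ we have $\det\rho_\sigma=1$. It follows that $\tr\rho_\sigma\ne2$ on a dense open subset of $g_i'H''$. For given $k$ there are only finitely many $\sigma(k,\chi)$, so we can choose $g_i^{(k)}$ in all these subsets. Now let $H'$ shrink slowly as $k$ grows.
\end{proof}

Let $\operatorname{char}H^2(C_0)$ be the characteristic ideal in $\Lambda[1/p]$. It is zero by definition if $H^2(C_0)$ is not torsion.

\begin{theorem}\label{div}
We have $(\gamma^2-1)\,L_p(E/K)\in\operatorname{char}H^2(C_0)$.
\end{theorem}
\begin{proof}
We may assume $L_p(E/K)\ne0$. Let $P$ be a height one prime of $\Lambda[1/p]$, and choose a datum by proposition \ref{choice}. Choose systems for the data of lemma \ref{approx}. Together they form a system of weight $2$ for the original datum, indexed by the pairs $(k,M)$. For this system we take the limit first in $M$ and then in $k$.

Fix $\chi\in\XX$ with $L_p(E/K)(\chi)\neq0$. For large $k$, proposition \ref{ribet} applies, so $\R_k(\chi)$ and $\LL_k^*(\chi)$ are linearly dependent. By proposition \ref{measures}(b), $\LL_k^*(\chi)$ tends to $\LL_2^*(\chi)$.

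The Selmer complexes over $\OO$ that define $\R_k(\chi)$, taken with no conditions away from $p$, have bounded ranks. Since $\rho_k\to\rho_2$, they converge to the complex defining $\R_2(\chi)$, and so do their localisation maps. Suppose $\R_2(\chi)\neq0$. Then $\dim Z=2h$ in the limit, hence also for almost all $k$, and the spaces $Z$ converge. Thus $\R_k(\chi)\to\R_2(\chi)$ after scaling.

In every case, $\R_2(\chi)$ and $\LL_2^*(\chi)$ are linearly dependent. Such $\chi$ are Zariski dense, so $\FF$ and $\LL_2^*$ are linearly dependent over the fraction field of $\Lambda$. Comparing the coefficients of $t_0^{4h}$ by lemma \ref{order}, we obtain
\[\det(1-\rho_2(g_0))^4\;L_p(E/K)\cdot\FF=\det\Theta\cdot\LL_2^* .\]
The coefficients of $\LL_2^*$ lie in $\Lambda$, and $\det\Theta$ generates the characteristic ideal at $P$. By proposition \ref{choice}, some coefficient of $\FF$ has order at most $\ord_P(\gamma^2-1)$ at $P$. This proves the theorem at $P$.
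\end{proof}

\subsection{Vanishing order of the $p$-adic L-function}\label{last}

We write $\epsilon(\cdot)$ for global root numbers.

\begin{proof}[Proof of theorem A]
Put $n=n(E/K)$. At the trivial character, $H^1$ of $C_0$ is an extension of $H^1_f(K,V_2)$ by $\bigoplus_{\p|p}H^0(K_\p,V_2/V_2^+)$ \cite[\S9.6]{Ne1}. Its dimension is $r=n+r_p(E/K)$. So $\Theta$ is an $r\times r$ matrix vanishing there, and $\det\Theta$ vanishes to order at least $r$. By theorem \ref{div}, the order $\nu$ of $L_p(E/K)$ is at least $r-1$. We may assume that $\nu$ is finite.

Apply the complex functional equation to \eqref{interp}, for $\chi$ ramified at all $\p|p$. The factors above $p$ cancel. So the involution $\chi\mapsto\chi^{-1}$ multiplies $L_p(E/K)$ by an element of $\Gamma$ and by the product of the local root numbers outside $p$. That product is $(-1)^n\epsilon(E/K)$. Hence $(-1)^\nu=(-1)^n\epsilon(E/K)$.

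The $p$-parity theorem holds for all elliptic curves over totally real fields \cite{DD,Ne2,GM}. Applied to $E$ and its twist by $K$, it gives $\epsilon(E/K)=(-1)^{r_p(E/K)}$. Thus $\nu\equiv r\pmod2$, and so $\nu\ge r$.
\end{proof}

\begin{proof}[Proof of theorem B]
By Kato's theorem we may assume $d=[F:\QQ]\ge2$. Put $n=n(E/F)$. Call a quadratic character $\eta$ of $F$ \emph{allowed} if the split multiplicative primes above $p$ are inert for it and the other primes above $p$ split. The twist $E^\eta$ is then $p$-ordinary and has no exceptional zero. So $L_p(E^\eta/F,0)\ne0$ if $L(E^\eta/F,1)\neq0$.

By \cite[Thm.~B]{FH}, if $\epsilon(E^\eta/F)=1$, then there is a quadratic character with non-zero central value that agrees with $\eta$ at any given finite set of places. For allowed $\eta$ we have
\[\epsilon(E/F)\,\epsilon(E^\eta/F)=(-1)^{n}\prod_{v|\infty}\eta_v(-1)\prod_{v\nmid p\infty}\epsilon_v,\qquad \epsilon_v=\eta_v(-1)\epsilon(\pi_v)\epsilon(\pi_v\otimes\eta_v).\]
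Here $\epsilon_v=1$ if $\eta_v$ is trivial or $\pi_v$ is a principal series. If $\pi_v$ is square-integrable, then $\epsilon_v=-1$ for some $\eta_v$, by the theorem of Tunnell and Saito.

Suppose that (ii) holds, or that $\epsilon(E/F)=(-1)^{n+d}$. Then there is a totally odd allowed $\eta$ with $L(E^\eta/F,1)\ne0$. Let $K$ be its field. By \eqref{interp}, the restriction of $L_p(E/K)$ to the cyclotomic line is $L_p(E/F,s)L_p(E^\eta/F,s)$ up to a unit. Theorem A now gives
\[\ord_{s=0}L_p(E/F,s)\ge\ord_{\underline s=\underline0}L_p(E/K,\underline s)\ge n(E/K)+r_p(E/K)\ge n+r_p(E/F).\]

The only case left is that $d$ is odd and $\epsilon(E/F)=(-1)^n$. Then there is a non-trivial totally even allowed $\eta$ with $L(E^\eta/F,1)\ne0$. Its field $F'$ is totally real of even degree, with $n(E/F')=n$ and $\epsilon(E/F')=(-1)^n$. So the case just treated applies to $E/F'$. Since $L_p(E/F',s)$ and $L_p(E/F,s)$ have the same order at $0$, and $r_p(E/F')\ge r_p(E/F)$, the theorem follows.
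\end{proof}

\end{document}
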